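\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\cS}{\mathcal S}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cM}{\mathcal M}
\newcommand{\cD}{\mathcal D}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Conv}{Conv}
\DeclareMathOperator{\VConv}{VConv}
\DeclareMathOperator{\PSH}{PSH}
\DeclareMathOperator{\VPSH}{VPSH}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\supp}{supp}

\title[Valuations on plurisubharmonic functions]{McMullen's conjecture and an irreducibility theorem for valuations on plurisubharmonic functions}
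\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine, up to closure, all continuous polynomial valuations on the continuous plurisubharmonic functions of a Stein manifold and on the continuous potentials of a compact K\"ahler manifold. They are generated by Bedford--Taylor integrals and by integrals quadratic in the gradient. On $\C^n$, a continuous homogeneous valuation of degree at least three that is invariant under adding affine functions is automatically invariant under adding pluriharmonic functions. For $n\ge2$, the holomorphic automorphism group acts irreducibly on the valuations of each degree with the latter invariance. We also obtain a Hadwiger-type theorem on projective space and treat subharmonic and quaternionic plurisubharmonic functions.
\end{abstract}

\maketitle

\section{Introduction}

A valuation on convex bodies is a functional satisfying $\mu(K\cup L)+\mu(K\cap L)=\mu(K)+\mu(L)$ whenever $K\cup L$ is convex. The modern structure theory of these functionals rests on the following result, whose first part had been conjectured by McMullen.

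\begin{theorem}[Alesker \cite{A01}]\label{thm:alesker}
Mixed volumes span a dense subspace of the continuous translation invariant valuations on convex bodies in $\R^N$. The even and the odd valuations of a fixed degree have no closed $\GL(N,\R)$-invariant subspaces other than the trivial ones.
\end{theorem}

On a class of functions, a valuation is a complex-valued functional with
\[
\mu(u\vee v)+\mu(u\wedge v)=\mu(u)+\mu(v)
\]
whenever $u$, $v$, their maximum $u\vee v$ and their minimum $u\wedge v$ belong to the class. It is \emph{dually epi-translation invariant} if adding an affine function to the argument does not change its value, and \emph{$k$-homogeneous} if $\mu(tu)=t^k\mu(u)$ for $t>0$. Throughout, classes of functions carry the topology of locally uniform convergence, and spaces of valuations that of uniform convergence on compact sets.

Let $\VConv(\R^N)$ be the space of continuous, dually epi-translation invariant valuations on the cone $\Conv(\R^N)$ of finite convex functions, and $\VConv_k(\R^N)$ its $k$-homogeneous part.

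\begin{theorem}[Colesanti--Ludwig--Mussnig \cite{CLM}, Knoerr \cite{K21}]\label{thm:GW}
We have $\VConv(\R^N)=\bigoplus_{k=0}^N\VConv_k(\R^N)$. For $\mu\in\VConv_k(\R^N)$ there is a compactly supported distribution on $(\R^N)^k$ whose value on $f^{\otimes k}$ is $\mu(f)$ for all smooth convex $f$.
\end{theorem}

These distributions go back to Goodey and Weil \cite{GW}. By studying their Fourier--Laplace transforms, Knoerr described the \emph{smooth} valuations, that is, the smooth vectors for translations of the domain.

\begin{theorem}[Knoerr \cite{K25}]\label{thm:PWS}
An element of $\VConv_k(\R^N)$ is smooth if and only if, on smooth convex functions, it is a finite sum of integrals of $k\times k$ minors of the Hessian against test functions.
\end{theorem}

He deduced a classification of the closed affine invariant subspaces of $\VConv_k(\R^N)$. For $k\ge1$ they form an infinite chain, so the second part of Theorem~\ref{thm:alesker} survives only in a weakened form.

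The link between valuations and Monge--Amp\`ere operators comes from pluripotential theory. B\l ocki \cite{Bl} found the identity that makes the complex Monge--Amp\`ere operator a valuation. Alesker \cite{A05,A19} used the complex and quaternionic operators to construct valuations on convex bodies and convex functions. These valuations are defined on all continuous plurisubharmonic functions. In this article we ask which other valuations exist on this larger class, and we prove both parts of Theorem~\ref{thm:alesker} for it.

Besides \cite{K25}, the closest earlier work is that of Colesanti, Knoerr and Pagnini \cite{CKP}. They showed that continuous, dually translation invariant valuations on Lipschitz functions on the sphere have degree at most two. Polynomial valuations on convex functions are studied in \cite{KU,HK}.

\subsection{Main results}

For a complex manifold $X$ of dimension $n$, let $\PSH(X)$ denote the \emph{continuous} real-valued plurisubharmonic functions. For a K\"ahler form $\omega$, let $\PSH(X,\omega)$ denote the continuous functions $u$ with $\omega+dd^cu\ge0$. Both sets are convex and contain $0$. A functional $\mu$ on such a set is \emph{polynomial} if there is $d$ such that, for all $u_1,\dots,u_r$ in the set, $\mu(\sum t_iu_i)$ is a polynomial of degree at most $d$ on the simplex $t_i\ge0$, $\sum t_i\le1$.

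We call a functional \emph{elementary} if it is a finite sum of terms
\begin{equation}\label{eq:elementary}
\int_Xu^j\,(dd^cu)^p\wedge\psi
\qquad\text{and}\qquad
\int_Xu^j\,\tau(du,du),
\end{equation}
with $j\ge0$ and $0\le p\le n$. Here $\psi$ is an $(n-p,n-p)$-form and $\tau$ is a density-valued symmetric bilinear form on the real cotangent bundle. Both are smooth and compactly supported. Elementary functionals are continuous polynomial valuations. Our main theorem is the converse, and it assumes no invariance.

\begin{maintheorem}\label{main:polynomial}
Let $\mu$ be a continuous polynomial valuation on $\PSH(X)$ with $X$ Stein, or on $\PSH(X,\omega)$ with $(X,\omega)$ compact K\"ahler.
\begin{enumerate}
\item On smooth functions, $\mu$ is a finite sum of terms \eqref{eq:elementary} in which $\psi$ and $\tau$ have compactly supported distributions as coefficients.
\item $\mu$ is the limit of a sequence of elementary valuations.
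\end{enumerate}
\end{maintheorem}

In the presence of enough symmetry this becomes an exact classification.

\begin{maincorollary}\label{main:hadwiger}
Let $\omega$ be the Fubini--Study form. The continuous, $U(n+1)$-invariant polynomial valuations on $\PSH(\C P^n,\omega)$ are precisely the linear combinations of the functionals
\[
u\mapsto\int_{\C P^n}u^j\,(\omega+dd^cu)^p\wedge\omega^{n-p},\qquad j\ge0,\quad 0\le p\le n.
\]
\end{maincorollary}

Let $\VPSH(\C^n)$ be the space of all continuous, dually epi-translation invariant valuations on $\PSH(\C^n)$. Here polynomiality is not assumed. Let $\VPSH_k(\C^n)$ be the $k$-homogeneous part, and $\VPSH^0_k(\C^n)$ its subspace of valuations invariant under adding pluriharmonic functions. For a test form $\psi$ of bidegree $(n-k,n-k)$ put
\[
\mu_\psi(u)=\int_{\C^n}(dd^cu)^k\wedge\psi .
\]

\begin{maintheorem}\label{main:mcmullen}
Restriction to convex functions is injective on $\VPSH(\C^n)$, and
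\[
\VPSH(\C^n)=\bigoplus_{k=0}^{\max(2,n)}\VPSH_k(\C^n).
\]
\begin{enumerate}
\item For $k\le2$, every smooth element of $\VConv_k(\C^n)$ extends to an element of $\VPSH_k(\C^n)$. These extensions are sequentially dense.
\item For $k\ge3$, we have $\VPSH_k(\C^n)=\VPSH_k^0(\C^n)$.
\item For $1\le k\le n$, the valuations $\mu_\psi$ are sequentially dense in $\VPSH^0_k(\C^n)$.
\end{enumerate}
\end{maintheorem}

Thus, from degree three on, continuity forces a valuation to depend only on $dd^cu$. The group $\Aut(\C^n)$ of holomorphic automorphisms acts on $\VPSH_k^0(\C^n)$ by $(F\mu)(u)=\mu(u\circ F)$. For this action irreducibility holds without any weakening.

\begin{maintheorem}\label{main:irreducible}
Let $n\ge2$ and $1\le k\le n$. Every nonzero $\Aut(\C^n)$-invariant subspace of $\VPSH^0_k(\C^n)$ is dense.
\end{maintheorem}

The first half of the proof applies to every potential theory given by a convex cone of symmetric matrices, see Theorem~\ref{thm:criterion}. We complete the classification in two further cases.

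\begin{maintheorem}\label{main:other}
Theorem~\ref{main:polynomial} holds for continuous quaternionic plurisubharmonic functions on $\HH^n$, with $(\partial\partial_Ju)^p$ in place of $(dd^cu)^p$ and $\psi$ of complementary bidegree. It holds for continuous subharmonic functions on $\R^N$, $N\ge2$, if the first term in \eqref{eq:elementary} is used only for $p=0$.
\end{maintheorem}

Two questions are not settled here. We do not decide which non-smooth coefficients in Theorem~\ref{main:polynomial}(1) give continuous valuations. We also do not treat valuations that are neither polynomial nor dually epi-translation invariant, such as $\int\phi\,|\nabla u|$.

\subsection{Plan of the article}

A polynomial valuation is encoded by a symbol, which is a distribution with values in a space of polynomials. Since differences of subsolutions form an algebra, continuity of the valuation imposes a pointwise condition on its symbol. We analyze this condition with functions that concentrate near a complex hypersurface. Hyperplanes and a highest weight argument, similar in spirit to the one in \cite{K25}, leave only the minors of $(u_{z_i\bar z_j})$, $(u_{z_iz_j})$ and $(u_{\bar z_i\bar z_j})$. A curved hypersurface then excludes the last two families from size two on.

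Section~\ref{sec:prelim} contains the facts on subsolutions and polynomials that we need. Section~\ref{sec:valuations} relates valuations to local multilinear forms. Symbols are studied in Section~\ref{sec:symbols}. Section~\ref{sec:classification} proves Theorems~\ref{main:polynomial} and~\ref{main:other} and Corollary~\ref{main:hadwiger}, and Section~\ref{sec:invariant} proves Theorems~\ref{main:mcmullen} and~\ref{main:irreducible}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Subsolutions}

Let $\Gamma$ be a closed convex cone of symmetric $N\times N$ matrices containing the positive semi-definite ones, as in \cite{HL}. Let $\cS(\Gamma)$ be the set of continuous functions on $\R^N$ all of whose mollifications have Hessian in $\Gamma$. This covers convex, subharmonic, and complex and quaternionic plurisubharmonic functions. If $\Phi$ is convex and nondecreasing in each variable and $u_i\in\cS(\Gamma)$, then $\Phi(u_1,\dots,u_r)\in\cS(\Gamma)$, by the chain rule and approximation.

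From now on $\cS$ denotes some $\cS(\Gamma)$ or one of the classes in Theorem~\ref{main:polynomial}. It is convex, closed under maxima and under adding constants, and its smooth elements are dense. On manifolds the last fact is Richberg's theorem \cite{Ri}.

Let $\cL$ be the complex span of $\cS$. We say that $v_j\to v$ \emph{tamely} in $\cL$ if $v_j=\sum_{i=1}^rc_iu_{i,j}$ and $v=\sum_{i=1}^rc_iu_i$, where the $c_i$ are fixed and $u_{i,j}\to u_i$ in $\cS$. Every element of $\cL$ is a tame limit of smooth functions. The next lemma uses classical devices of pluripotential theory.

\begin{lemma}\label{lem:algebra}
\begin{enumerate}
\item Smooth functions belong to $\cL$, and $C^2_{\mathrm{loc}}$-convergence of smooth functions is tame.
\item $\cL$ is an algebra, and multiplication preserves tame convergence.
\item Let $X$ be as in Theorem~\ref{main:polynomial}. Let $U\subset X$ be identified with a ball in $\C^n$ by a chart defined near $\overline U$, and let $\chi\in C_c^\infty(U)$. Multiplication by $\chi$ maps the space $\cL$ of $X$ to that of $\C^n$ and conversely, preserving tame convergence.
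\end{enumerate}
\end{lemma}

\begin{proof}
(1) A $C^2_{\mathrm{loc}}$-bounded family of real functions is moved into $\cS$ by adding one sufficiently convex smooth function on $\R^N$, or a rapidly growing convex function of a strictly plurisubharmonic exhaustion in the Stein case. In the compact case, divide by a constant.

(2) Let $u_j\to u$ and $u_j'\to u'$ in $\cS$. Adding a fixed nonnegative element of $\cS$ (a constant in the compact case) makes all these functions nonnegative. So we may assume that they are nonnegative. Now use
\[
2u_ju_j'=(u_j+u_j')^2-u_j^2-u_j'^2 .
\]
If $\cS$ is a cone, the three squares lie in $\cS$. In the compact case they do after division by a fixed constant, since $dd^c(v^2)\ge-2(\sup v)\,\omega$ for nonnegative $v\in\cS$.

(3) As $\C^n$ is Stein, it suffices to treat the following situation: $v_j\to v$ uniformly on $U$, the functions are bounded and continuous, and $dd^cv_j$ is bounded below by a fixed smooth form on $X$. Choose $q\in C^\infty(X)$ such that, for all $j$, $q<v_j$ on $\supp\chi$ and $q>v_j$ off a fixed compact subset of $U$. Let $\tilde v_j$ be $v_j\vee q$ on $U$ and $q$ elsewhere. Then $dd^c\tilde v_j$ is bounded below on $X$ by a fixed smooth form, so $\tilde v_j$ converges tamely, as in (1). Since $\chi v_j=\chi\tilde v_j$, the claim follows from (2).
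\end{proof}

We will use two continuity properties. First, $dd^cu_1\wedge\dots\wedge dd^cu_p$ is a current with measure coefficients for continuous plurisubharmonic $u_i$. It is weakly continuous under locally uniform convergence, and its local mass is bounded in terms of local sup norms \cite{BT,De}. The same weak continuity of measures holds for $\partial\partial_Ju_1\wedge\dots\wedge\partial\partial_Ju_p$ on $\HH^n$ \cite[Theorem 1.10]{AV}.

Second, locally uniform convergence of continuous subharmonic functions implies $L^2_{\mathrm{loc}}$-convergence of their gradients. Indeed, for smooth subharmonic $u,u'$, with $h=u-u'$ and a test function $\chi\ge0$,
\[
\int\chi|\nabla h|^2=\frac12\int h^2\Delta\chi-\int\chi h\,\Delta h
\le\frac12\int h^2\Delta\chi+\sup_{\supp\chi}|h|\int(u+u')\Delta\chi .
\]

\subsection{Symmetric polynomials and minors}\label{sec:minors}

Let $\cP_m$ be the space of polynomials in $w_1,\dots,w_m\in\C^N$, and put
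\[
w_0=-(w_1+\dots+w_m).
\]
The group $S_{m+1}$ acts on $\cP_m$ by permuting $w_0,\dots,w_m$. We call its invariants \emph{symmetric}.

Let $\cM_p\subset\cP_p$ be the span of the products of two $p\times p$ minors of $(w_1,\dots,w_p)$. Thus $\cM_0=\C$, and $\cM_1$ consists of all quadratic forms. For $Q\in\cM_p$ and $p\le m$ define the symmetric polynomial
\[
Q^\#=\sum_{0\le j_1<\dots<j_p\le m}Q(w_{j_1},\dots,w_{j_p})\in\cP_m .
\]
Since $Q(wg)=\det(g)^2Q(w)$ for $p\times p$ matrices $g$,
\begin{equation}\label{eq:sharp}
Q^\#(w_1,\dots,w_p,0,\dots,0)=(p+1)\,Q(w_1,\dots,w_p).
\end{equation}
In particular, $Q\mapsto Q^\#$ is injective.

If $\R^N=\C^n$, we write $w_j=(\xi_j,\eta_j)\in\C^n\times\C^n$, where the coordinates $\xi_{i,j}$ and $\eta_{i,j}$ correspond to $\partial/\partial z_i$ and $\partial/\partial\bar z_i$. The group $G=\GL(n,\C)\times\GL(n,\C)$ acts on $\cP_m$. Complex linear changes of coordinates act through the Zariski dense subgroup of pairs $(g,\bar g)$.

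Let $\cM_p^{2,0}$, $\cM_p^{1,1}$, $\cM_p^{0,2}\subset\cM_p$ be spanned, respectively, by the products of two $p$-minors of $\xi$, of one of $\xi$ and one of $\eta$, and of two of $\eta$. For $p\le n$ they are irreducible $G$-modules with highest weights $(2^p;0)$, $(1^p;1^p)$ and $(0;2^p)$. For $p>n$ they vanish.

\begin{lemma}\label{lem:weights}
Let $E\subset\cP_m$ be an irreducible $G$-module of symmetric polynomials. Assume that its elements have total degree at most two in the variables $\xi_{1,j},\eta_{1,j}$, $1\le j\le m$. Then $E$ is $(\cM_p^{2,0})^\#$, $(\cM_p^{1,1})^\#$ or $(\cM_p^{0,2})^\#$ for some $0\le p\le\min(m,n)$.
\end{lemma}

\begin{proof}
We use standard facts from \cite{FH}. Let $H$ be the $m$-dimensional standard representation of $S_{m+1}$. By the Cauchy formula,
\[
\cP_m=\bigoplus_{\lambda,\nu}(S_\lambda\C^n\otimes S_\nu\C^n)\otimes(S_\lambda H\otimes S_\nu H)
\]
as a module over $G\times S_{m+1}$. Let $(\lambda;\nu)$ be the highest weight of $E$. A highest weight vector has degree $\lambda_1+\nu_1$ in the listed variables, so $\lambda_1+\nu_1\le2$. The two diagrams therefore have at most two columns in total, of lengths $p,q\ge0$, say. Hence $S_\lambda H\otimes S_\nu H$ is a summand of $\Lambda^pH\otimes\Lambda^qH$.

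The representations $\Lambda^pH$, $0\le p\le m$, are irreducible, self-dual and pairwise inequivalent. So $p=q\le m$, and $(\lambda;\nu)$ occurs exactly once among the symmetric polynomials. It is one of the three highest weights listed above, and by \eqref{eq:sharp} this occurrence is the asserted one.
\end{proof}

\section{Polynomial valuations}\label{sec:valuations}

\subsection{Polarization and locality}

\begin{definition}
A \emph{local form} is a multilinear map $B:\cL^k\to\C$ that is continuous on $\cS^k$ and vanishes whenever two of its arguments have disjoint supports.
\end{definition}

Continuity on $\cS^k$ is equivalent to continuity under tame convergence. By Lemma~\ref{lem:algebra}(1), such a map is determined by its values on test functions.

It also suffices to check the vanishing condition on test functions. Indeed, given two disjoint closed sets, choose smooth $\chi,\chi'$ with disjoint supports that equal $1$ on them. Then $B(\chi\,\cdot,\chi'\,\cdot,\dots)$ is tamely continuous and vanishes on test functions, so it vanishes identically. In particular, the polarizations of the terms \eqref{eq:elementary}, and of their analogues in Theorem~\ref{main:other}, are local forms.

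For convex functions, versions of the two implications below appear in \cite{K21,KU} and \cite{K25b}.

\begin{proposition}\label{prop:local}
The continuous polynomial valuations on $\cS$ are exactly the finite sums of a constant and of functionals $u\mapsto B(u,\dots,u)$ with $B$ a symmetric local form.
\end{proposition}

\begin{proof}
Let $\mu$ be a continuous polynomial valuation, and write $\mu(tu)=\sum_kt^k\mu_k(u)$ for $0\le t\le1$. By interpolation, $\mu_k(u)$ is a fixed linear combination of finitely many values $\mu(t_lu)$. So $\mu_k$ is a valuation. Likewise
\[
B(u_1,\dots,u_k)=\frac1{k!}\,\partial_{t_1}\cdots\partial_{t_k}\big|_{t=0}\,\mu\Big(\sum_it_iu_i\Big)
\]
is continuous on $\cS^k$. In each argument it is affine and vanishes at $0$. It therefore extends to a symmetric multilinear form on $\cL$, and $B(u,\dots,u)=\mu_k(u)$.

Let $k\ge2$, let $g,h\ge0$ be test functions with disjoint supports, and let $v$ be a real test function. Let $u_0$ be $|x|^2$ on $\R^N$, a smooth strictly plurisubharmonic function in the Stein case, and $0$ in the compact case. For small $r,s,t\ge0$ and $u=u_0+rv$, the valuation property gives
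\[
\mu_k(u+sg+th)+\mu_k(u)=\mu_k(u+sg)+\mu_k(u+th).
\]
The coefficient of $str^{k-2}$ yields $B(g,h,v,\dots,v)=0$. Polarization in $v$ and linearity in $g,h$ show that $B$ is local.

Conversely, let $B$ be a symmetric local form and $\mu(u)=B(u,\dots,u)$. Suppose that $u$, $v$ and $f=u\wedge v$ lie in $\cS$. For $\eps>0$, the functions $g=(u-v-\eps)_+$ and $h=(v-u-\eps)_+$ have disjoint supports. Moreover,
\[
f+g=f\vee(u-\eps),\qquad f+h=f\vee(v-\eps),
\]
and their maximum $f+g+h$ belong to $\cS$. Expanding by multilinearity gives $\mu(f+g+h)+\mu(f)=\mu(f+g)+\mu(f+h)$. Now let $\eps\to0$.
\end{proof}

\subsection{Dually epi-translation invariant valuations}

\begin{proposition}\label{prop:automatic}
Every continuous, dually epi-translation invariant valuation $\mu$ on $\cS(\Gamma)$ is polynomial and is determined by its restriction to $\Conv(\R^N)$. The associated symmetric local forms vanish if one argument is affine.
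\end{proposition}

\begin{proof}
Let $G_0,\dots,G_N$ be the distributions that Theorem~\ref{thm:GW} assigns to the restriction of $\mu$. Let $u\in\cS(\Gamma)$ be smooth, and choose a smooth convex $f$ such that $u+f$ is convex. For $t\ge1$,
\[
\mu(u+tf)=\sum_kG_k\big[(u+tf)^{\otimes k}\big].
\]
The restriction of $\mu(u+\cdot)$ to convex functions belongs to $\VConv(\R^N)$. Hence the left side is a polynomial on all of $[0,\infty)$, and the identity holds for $t=0$. Since smooth elements are dense, this proves the first assertion.

Each $\mu_k$ inherits the invariance of $\mu$. Differentiating $\mu_k(u+t\ell)$ for affine $\ell$ and polarizing gives the second assertion.
\end{proof}

\section{Symbols of Goodey--Weil distributions}\label{sec:symbols}

In this section $\cS=\cS(\Gamma)$ and $k=m+1$.

\subsection{A criterion for continuity}

For $M\in\cP_m$ let $L_M$ be the multilinear differential operator obtained by sending the monomial $w_1^{\alpha_1}\cdots w_m^{\alpha_m}$ to $\partial^{\alpha_1}v_1\cdots\partial^{\alpha_m}v_m$.

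By the kernel theorem, a local form is given on smooth functions by a compactly supported distribution on $(\R^N)^k$. Its support lies in the diagonal. By \cite[Theorem 2.3.5]{Ho} and integration by parts,
\begin{equation}\label{eq:symbol}
B(v_0,\dots,v_m)=\sum_l\big\langle T_l,\;v_0\,L_{M_l}(v_1,\dots,v_m)\big\rangle
\end{equation}
for smooth $v_j$, with finitely many compactly supported distributions $T_l$ and polynomials $M_l$. The element $\sigma_B=\sum_lT_l\otimes M_l$ is uniquely determined, as one sees by inserting exponentials for $v_1,\dots,v_m$. We call it the \emph{symbol} of $B$. We use the same name for any expression \eqref{eq:symbol}, whether or not it extends to $\cL$.

Let $R$ be a homogeneous polynomial in $m+1$ vectors. Moving all derivatives off $v_0$ shows that
\begin{equation}\label{eq:leading}
\langle T,L_R(v_0,\dots,v_m)\rangle\quad\text{has symbol}\quad T\otimes R(w_0,\dots,w_m)+\text{terms of lower degree},
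\end{equation}
where $w_0=-(w_1+\dots+w_m)$. Consequently, if $B$ is symmetric, the part of highest degree of $\sigma_B$ takes values in the symmetric polynomials.

For a test function $\rho$, the mollification
\[
B_\rho(v_0,\dots,v_m)=\int\rho(y)\,B\big(v_0(\cdot+y),\dots,v_m(\cdot+y)\big)\,dy
\]
of a local form is a local form with symbol $\sigma_B*\rho$. The map $(y,u)\mapsto u(\cdot+y)$ is continuous. Hence $B_\rho\to B$ uniformly on compact subsets of $\cS^k$ along an approximate identity.

Let $\cD_m\subset\cP_m$ be the space of all $M$ such that $\phi\otimes M$ is the symbol of a local form for every test function $\phi$.

\begin{theorem}\label{thm:criterion}
The space $\cD_m$ is graded, finite dimensional, and invariant under the linear changes of coordinates that preserve $\cS$. The symbol of every local form takes values in $\cD_m$. Conversely, every smooth compactly supported $\cD_m$-valued function is the symbol of a local form.
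\end{theorem}

\begin{proof}
The invariance and the last assertion follow from the definition. Invariance under dilations shows that $\cD_m$ is graded.

Let $M\in\cD_m$ be homogeneous of degree $r>2k$, and let $y_0,\dots,y_m\in\R^N$ have sum zero. The functions $v_j=t^{-r/k}e^{it\langle y_j,\cdot\rangle}$ tend to $0$ in $C^2$ as $t\to\infty$, while $v_0L_M(v_1,\dots,v_m)=M(iy_1,\dots,iy_m)$. Thus $M=0$, and $\cD_m$ is finite dimensional.

Now let $B$ be a local form. Since $\sigma_B*\rho\to\sigma_B$, we may assume that $\sigma=\sigma_B$ is smooth. Let $E$ be the span of its values, and choose points $x_i$ such that the $\sigma(x_i)$ form a basis of $E$. Then the $\sigma(x+x_i)$ form a basis for all $x$ in a neighborhood of $0$. For $M\in E$ and a test function $\phi$ supported in this neighborhood, we can therefore write
\[
\phi(x)M=\sum_ic_i(x)\,\sigma(x+x_i)
\]
with test functions $c_i$. Here $\sigma(\cdot+x_i)$ is the symbol of a translate $B_i$ of $B$. So $\phi\otimes M$ is the symbol of $\sum_iB_i(c_iv_0,v_1,\dots,v_m)$, which is a local form by Lemma~\ref{lem:algebra}. Translations and a partition of unity remove the restriction on $\phi$. Hence $E\subset\cD_m$.
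\end{proof}

\subsection{Concentration along complex hypersurfaces}

Now let $\cS=\PSH(\C^n)$.

\begin{lemma}\label{lem:log}
Let $M\in\cD_m$, let $\phi$ be a test function and let $\pi$ be an entire function. Suppose that each $v_j$ is either a fixed smooth function or has the form $c\,\beta(\pi/\eps)$, with $c$ smooth and $\beta\in C_c^\infty(\C)$. Then, as $\eps\to0$,
\[
\int\phi\,v_0\,L_M(v_1,\dots,v_m)=O(|\log\eps|^k).
\]
\end{lemma}

\begin{proof}
Let $B$ be the local form with symbol $\phi\otimes M$. Continuity at $0$ and homogeneity give a compact set $K$ with
\[
|B(u_0,\dots,u_m)|\le C\prod_j\sup_K|u_j|\qquad\text{for }u_j\in\cS .
\]
It therefore suffices to write $v=c\,\beta(\pi/\eps)$ as a difference of plurisubharmonic functions that are $O(|\log\eps|)$ on $K$. We may assume that $c$ has compact support and that $c$ and $\beta$ are real.

Let $\supp\beta\subset\{|t|\le R\}$. Since $\pi$ is holomorphic, the Levi form of $v$ at a vector $Z$ is bounded in absolute value by
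\[
C\big(|Z|^2+\eps^{-2}\,1_{\{|\pi|\le R\eps\}}\,|d\pi(Z)|^2\big).
\]
The Levi form of $\log(|\pi|^2+\eps^2)$ is $\eps^2(|\pi|^2+\eps^2)^{-2}|d\pi(Z)|^2$. Hence
\[
h=C'\big(|z|^2+\log(|\pi|^2+\eps^2)\big)
\]
and $v+h$ are plurisubharmonic for some $C'$ independent of $\eps$. Both are $O(|\log\eps|)$ on $K$.
\end{proof}

In the next two proofs, $\phi\ge0$ is a test function with $\phi(0)>0$.

\begin{lemma}\label{lem:flat}
Every $M\in\cD_m$ has total degree at most two in the variables $\xi_{1,j},\eta_{1,j}$.
\end{lemma}

\begin{proof}
Let $r$ be this degree, and write $z=(z_1,z')$. For $1\le j\le m$ take $v_j=e_j(z')\,\beta_j(z_1/\eps)$, where $e_j$ is the exponential of a linear function of $z'$ and $\bar z'$. Then
\[
L_M(v_1,\dots,v_m)=e_1\cdots e_m\sum_{s\le r}\eps^{-s}\theta_s(z_1/\eps)
\]
with $\theta_s\in C_c^\infty(\C)$ independent of $\eps$. If the $\beta_j$ agree with exponentials near $0$, then $\theta_r(0)$ is the value of the degree $r$ part of $M$ at a point of our choice. So we may assume $\theta_r\neq0$.

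Take $v_0=(e_1\cdots e_m)^{-1}\,\overline{\theta_r}(z_1/\eps)$. The integral in Lemma~\ref{lem:log} equals
\[
\eps^{2-r}\Big(\int_\C|\theta_r|^2\int\phi(0,z')\,dz'+o(1)\Big).
\]
Therefore $r\le2$.
\end{proof}

\begin{lemma}\label{lem:curved}
For $2\le p\le\min(m,n)$, neither $(\cM_p^{2,0})^\#$ nor $(\cM_p^{0,2})^\#$ is contained in $\cD_m$.
\end{lemma}

\begin{proof}
By complex conjugation it suffices to treat the first space. Let $Q=\det(\xi_{i,j})_{i,j\le p}^2$. We show that $Q^\#\notin\cD_m$.

Put $\pi=z_1+z_2^2/2$. Choose $\beta\in C_c^\infty(\C)$ such that $\theta=\beta'\beta''$ does not vanish identically, where primes denote the Wirtinger derivative $\partial/\partial t$. Let $v=\beta(\pi/\eps)$. Then
\[
v_{z_1z_1}=\eps^{-2}\beta'',\qquad
v_{z_1z_2}=\eps^{-2}z_2\beta'',\qquad
v_{z_2z_2}=\eps^{-2}z_2^2\beta''+\eps^{-1}\beta',
\]
with $\beta'$ and $\beta''$ evaluated at $\pi/\eps$. Take $v_1=v_2=v$, $v_j=z_j^2/2$ for $3\le j\le p$, and $v_j=1$ for $j>p$. By \eqref{eq:sharp},
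\[
L_{Q^\#}(v_1,\dots,v_m)=2(p+1)\big(v_{z_1z_1}v_{z_2z_2}-v_{z_1z_2}^2\big)=2(p+1)\,\eps^{-3}\theta(\pi/\eps).
\]
Take $v_0=\bar\theta(\pi/\eps)$. The coordinates $(\pi,z_2,\dots,z_n)$ preserve volume, so the integral in Lemma~\ref{lem:log} is asymptotic to a positive multiple of $\eps^{-1}$. This is not $O(|\log\eps|^k)$.
\end{proof}

\begin{proposition}\label{prop:symbols}
Every homogeneous symmetric element of $\cD_m$ has the form $Q^\#$ for some $0\le p\le m$, where $Q\in\cM_p$ if $p\le1$ and $Q\in\cM_p^{1,1}$ if $p\ge2$.
\end{proposition}

\begin{proof}
By Theorem~\ref{thm:criterion} and Zariski density, the symmetric elements of $\cD_m$ form a $G$-module. Apply Lemmas~\ref{lem:flat}, \ref{lem:weights} and~\ref{lem:curved} to its irreducible summands, and note that $Q^\#$ has degree $2p$.
\end{proof}

\section{Classification of polynomial valuations}\label{sec:classification}

\subsection{Proof of Theorem~\ref{main:polynomial}}

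By Proposition~\ref{prop:local} we may assume that $\mu(u)=B(u,\dots,u)$, where $B$ is a symmetric local form with $k=m+1$ arguments.

\begin{proof}[Proof for $X=\C^n$]
For $p$ and $Q$ as in Proposition~\ref{prop:symbols} and a compactly supported distribution $T$, let $B_{T,Q}$ be the polarization, on smooth functions, of
\[
\begin{cases}
\langle T,\;u^{k-p}L_Q(u,\dots,u)\rangle&\text{if }p\ne1,\\
\langle T,\;u^{k-2}Q(\nabla u)\rangle&\text{if }p=1.
\end{cases}
\]
For $Q\in\cM_p^{1,1}$, the function $L_Q(u,\dots,u)$ is a linear combination of the coefficients of $(dd^cu)^p$. So these expressions have the form \eqref{eq:elementary}.

By \eqref{eq:leading}, the part of highest degree of the symbol of $B_{T,Q}$ is a nonzero multiple of $T\otimes Q^\#$. For $p=1$ this uses $\sum_{i\ne j}\tilde Q(w_i,w_j)=-\sum_jQ(w_j)$, where $\tilde Q$ is the bilinear form of $Q$. Moreover, the whole symbol takes values in $\cD_m$, because its convolution with any test function $\rho$ is the symbol of the local form $B_{T*\rho,Q}$.

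We claim that every symmetric expression \eqref{eq:symbol} whose symbol $\sigma$ takes values in $\cD_m$ is a finite sum of forms $B_{T,Q}$ with $\supp T\subset\supp\sigma$. Since $\cD_m$ is graded, the part of highest degree of $\sigma$ takes values in the symmetric elements of $\cD_m$. By Proposition~\ref{prop:symbols} it equals $\sum_lT_l\otimes Q_l^\#$ with $\supp T_l\subset\supp\sigma$. Subtracting suitable multiples of the $B_{T_l,Q_l}$ lowers the degree and preserves both hypotheses. The claim follows by induction.

By Theorem~\ref{thm:criterion} the claim applies to $B$, which proves (1). Mollifying $B$ replaces each $T$ by $T*\rho$. So $u\mapsto B_\rho(u,\dots,u)$ is elementary, which proves (2).
\end{proof}

\begin{proof}[Proof for general $X$]
The kernel of $B$ is supported on the diagonal over a compact set $K\subset X$. Cover $K$ by finitely many coordinate balls $U_i$ as in Lemma~\ref{lem:algebra}(3). Choose $c_i,\chi_i\in C_c^\infty(U_i)$ with $\sum c_i=1$ near $K$ and $\chi_i=1$ near $\supp c_i$.

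By that lemma, the symmetrization of
\[
(v_0,\dots,v_m)\mapsto B(c_iv_0,\chi_iv_1,\dots,\chi_iv_m)
\]
is a local form $B_i$ for $\PSH(\C^n)$. Its symbol is supported in $\supp c_i$. We have
\[
\mu(u)=\sum_iB_i(\chi_iu,\dots,\chi_iu)
\]
for smooth $u$, and hence for all $u\in\cS$. The case of $\C^n$, with its statement on supports, gives (1).

Let $\rho_j$ be an approximate identity. For large $j$ the functional
\[
\mu^{(j)}(u)=\sum_i(B_i)_{\rho_j}(\chi_iu,\dots,\chi_iu)
\]
is elementary. If $u_j\to u$ in $\cS$, then $\chi_iu_j\to\chi_iu$ tamely on $\C^n$. Since $(B_i)_{\rho_j}\to B_i$ uniformly on compact subsets of $\PSH(\C^n)^k$, we get $\mu^{(j)}(u_j)\to\mu(u)$. As $\cS$ is metrizable, $\mu^{(j)}\to\mu$ uniformly on compact sets.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{main:hadwiger}]
The listed functionals are elementary and invariant. Conversely, average the representation in Theorem~\ref{main:polynomial}(1) over $U(n+1)$. The coefficients become invariant, and therefore smooth. Thus each $\psi$ is a multiple of $\omega^{n-p}$, and each $\tau(du,du)$ is a multiple of $du\wedge d^cu\wedge\omega^{n-1}$. By Stokes' theorem,
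\[
\int u^j\,du\wedge d^cu\wedge\omega^{n-1}=-\frac1{j+1}\int u^{j+1}dd^cu\wedge\omega^{n-1}.
\]
Writing $dd^cu=(\omega+dd^cu)-\omega$ gives the assertion for smooth $u$. Continuity gives it in general.
\end{proof}

\subsection{Proof of Theorem~\ref{main:other}}

The proof for $\C^n$ used plurisubharmonicity only through Proposition~\ref{prop:symbols} and the continuity of the elementary functionals. It remains to determine the homogeneous symmetric elements $M\in\cD_m$ in the two new cases.

\begin{proof}[The quaternionic case]
Every imaginary unit quaternion $I$ defines a complex structure on $\HH^n$. Quaternionic lines are $I$-complex planes, so $I$-plurisubharmonic functions are quaternionic plurisubharmonic. Hence Proposition~\ref{prop:symbols} applies to $M$ for every $I$. We get $M=Q^\#$, where $Q$ does not depend on $I$ by \eqref{eq:sharp}. For $p\le1$ nothing more is needed.

For $p\ge2$, $Q$ lies in the intersection $E$ of the spaces $\cM_p^{1,1}$ over all $I$. Identify the complexified dual of $\HH^n$ with $\C^{2n}\otimes\C^2$, so that the unit quaternions act on $\C^2$ and the two columns are the variables $\xi,\eta$ for a fixed $I$. The unit quaternions permute the complex structures, so $E$ is a module over their complexification $\SL(2,\C)$. The diagonal torus acts trivially on $\cM_p^{1,1}$. Hence $\SL(2,\C)$ acts trivially on $E$.

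Thus $Q$, as a polynomial in the $2n\times2p$ matrix $(\xi\,|\,\eta)$, is invariant under right multiplication by $\SL(p,\C)\times\SL(p,\C)$ and by $1\otimes\SL(2,\C)$. The Lie algebra generated by these groups contains $A\otimes1$, $1\otimes Y$ and $A\otimes\operatorname{diag}(1,-1)$ for all traceless $A$ and $Y$. It then contains all $A\otimes Y$, and so it is $\mathfrak{sl}(2p,\C)$.

By the first fundamental theorem of invariant theory, $Q$ is a linear combination of maximal minors of $(\xi\,|\,\eta)$. The symbol of $\partial\partial_J$ is a multiple of $\xi\wedge\eta$. So $L_Q(u,\dots,u)$ is a linear combination of coefficients of $(\partial\partial_Ju)^p$, as required.
\end{proof}

\begin{proof}[The subharmonic case]
Lemma~\ref{lem:log} holds for $\pi=x_1+ix_2$, with the Laplacian in place of the Levi form. The proof of Lemma~\ref{lem:flat} and rotation invariance show that $M$ has degree at most two when $w_1,\dots,w_m$ move parallel to any fixed real $2$-plane.

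The symmetric polynomials with this property form a module over $\GL(N,\R)$, and hence over $\GL(N,\C)$. Its highest weights satisfy $\lambda_1+\lambda_2\le2$, so $\lambda=(2)$ or $\lambda=(1^p)$. In the notation of Lemma~\ref{lem:weights}, the invariants of $S^2H$ form a line, and $\Lambda^pH$ has no nonzero invariants for $p\ge1$. Therefore $M=Q^\#$ with $Q\in\cM_0$ or $Q\in\cM_1$.
\end{proof}

\section{Invariant subspaces}\label{sec:invariant}

\subsection{Proof of Theorem~\ref{main:mcmullen}}

We use the $dd^c$-lemma on $\C^n$: every closed smooth form of bidegree $(p,q)$ with $p,q\ge1$ is $dd^c$-exact.

\begin{proposition}\label{prop:current}
Let $\mu\in\VPSH_k(\C^n)$ with $k\ge3$, or $\mu\in\VPSH_k^0(\C^n)$ with $k\in\{1,2\}$. There is a compactly supported current $R$ such that $\mu(u)=\langle R,(dd^cu)^k\rangle$ for all smooth $u\in\PSH(\C^n)$.
\end{proposition}

\begin{proof}
Let $B$ be the symmetric local form of $\mu$ and $m=k-1$. We first show that, on smooth functions,
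\begin{equation}\label{eq:T}
B(v_0,\dots,v_m)=\langle T,\;v_0\,dd^cv_1\wedge\dots\wedge dd^cv_m\rangle,
\end{equation}
where $T$ is a compactly supported current that vanishes on all $dd^c$-closed $(m,m)$-forms. For $m=0$ this is the hypothesis. Let $m\ge1$.

By Proposition~\ref{prop:automatic}, $B$ vanishes if some $v_j$ is affine. Inserting first constants and then linear functions shows that every monomial in $\sigma_B$ has degree at least two in each $w_j$. On the other hand, $\sigma_B$ has total degree at most $2m$ by Proposition~\ref{prop:symbols}. So $\sigma_B$ is homogeneous of degree $2m$.

For $m\ge2$, that proposition and \eqref{eq:sharp} show that $\sigma_B$ takes values in $\cM_m^{1,1}$. For $m=1$ the same follows by inserting the pluriharmonic functions $z_iz_j$ and $\bar z_i\bar z_j$ for $v_1$. This gives \eqref{eq:T}. If $m>n$ then $B=0$, so let $m\le n$.

Let $h$ be pluriharmonic and $\Theta$ a constant $(m-1,m-1)$-form. By the symmetry of $B$, $\langle T,h\,dd^cv\wedge\Theta\rangle=0$ for all smooth $v$. That is, $dd^c(hT)\wedge\Theta=0$. The choices $h=1$ and $h=z_i$ give $dz_i\wedge\bar\partial T\wedge\Theta=0$ for all $i$ and $\Theta$. Hence $\bar\partial T=0$. In the same way $\partial T=0$.

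Now let $\theta$ be a $dd^c$-closed $(m,m)$-form. Then $\partial\theta$ is closed, so $\partial\theta=\partial\bar\partial\gamma$ for some $\gamma$. The form $\theta-\bar\partial\gamma$ is $\partial$-closed, hence $\partial$-exact. It follows that $\langle T,\theta\rangle=0$, as claimed.

Finally, the image of $dd^c$ on smooth $(m,m)$-forms consists of all closed $(k,k)$-forms, and so it is a closed subspace. By the open mapping theorem and the Hahn--Banach theorem, there is a compactly supported current $R$ with $\langle T,\theta\rangle=\langle R,dd^c\theta\rangle$ for all $\theta$. Insert $\theta=u\,(dd^cu)^m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main:mcmullen}]
Injectivity and the existence of a homogeneous decomposition follow from Propositions~\ref{prop:local} and~\ref{prop:automatic}. Proposition~\ref{prop:current} and the density of smooth functions give (2), and they give $\VPSH_k(\C^n)=0$ for $k>\max(2,n)$. The mollifications of the valuation in that proposition are the $\mu_{R*\rho}$, which proves (3).

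For (1), apply Theorem~\ref{thm:PWS}. Smooth valuations of degree one extend after integration by parts. In degree two, use the identity
\[
2(u_{ik}u_{jl}-u_{il}u_{jk})=\partial_i\partial_l(u_ju_k)+\partial_j\partial_k(u_iu_l)-\partial_i\partial_k(u_ju_l)-\partial_j\partial_l(u_iu_k)
\]
for real partial derivatives. It rewrites a smooth valuation as $\int\tau(du,du)$, which is elementary. These extensions are invariant under adding affine functions. Conversely, the mollifications of any element of $\VPSH_k(\C^n)$ converge to it, and their restrictions to convex functions are smooth.
\end{proof}

\subsection{Proof of Theorem~\ref{main:irreducible}}

We need the following fact from Anders\'en--Lempert theory \cite{AL,BF}. For $n\ge2$, a polynomial map $\C^n\to\C^n$ with invertible differential at $0$ agrees at $0$, to any prescribed order, with an automorphism.

\begin{proof}[Proof of Theorem~\ref{main:irreducible}]
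Let $W\ne0$ be a closed invariant subspace. Let $\Psi$ be the space of test forms $\psi$ with $\mu_\psi\in W$. It is $\Aut(\C^n)$-invariant. It is also closed, by the mass bounds for $(dd^cu)^k$. The mollifications of an element of $W$ are limits of linear combinations of its translates, so they lie in $W$. By Proposition~\ref{prop:current}, some $\psi\in\Psi$ therefore has $\mu_\psi\ne0$.

Let $Z$ be the annihilator of $\Psi$ in the space of currents of bidegree $(k,k)$. It is weakly closed and invariant. If $Z=0$, then $\Psi$ contains all test forms, and $W=\VPSH^0_k(\C^n)$ by Theorem~\ref{main:mcmullen}(3). Assume that $Z\neq0$.

If $\theta\in Z$ is smooth, its pullback under $z\mapsto tz$ annihilates $\Psi$ for all $t\in\C$. Differentiating in $t$ and $\bar t$ at $0$ shows that $Z$ contains each part of the Taylor series of $\theta$ that is homogeneous in $z$ and in $\bar z$. By mollification and translation, $Z$ contains a smooth form that does not vanish at $0$. Hence it contains a nonzero constant form. The constant $(k,k)$-forms are irreducible under $\GL(n,\C)$, so $Z$ contains all of them.

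For a holomorphic map $F$ put $\alpha(F)=dF_1\wedge\dots\wedge dF_k$, and let $\alpha_r(F)$ be the part with homogeneous coefficients of degree $r$. Pulling back a constant form by $F\in\Aut(\C^n)$ and taking Taylor components gives
\[
\int\alpha_r(F)\wedge\overline{\alpha_s(F)}\wedge\psi=0\qquad\text{for all }r,s\ge0\text{ and }\psi\in\Psi .
\]
The left side is a polynomial in a finite jet of $F$ and in its conjugate. By the fact quoted above, it vanishes on a nonempty open set of jets. It therefore vanishes identically, with the jet and its conjugate treated as independent variables. Thus $Z$ contains
\[
\alpha(F)\wedge\overline{\alpha(F')}=\pm\,\partial\bar\partial\big(F_1\overline{F'_1}\big)\wedge\dots\wedge\partial\bar\partial\big(F_k\overline{F'_k}\big)
\]
for all polynomial maps $F$ and $F'$.

It follows that $(dd^cu)^k\in Z$ for every polynomial $u$ in $z$ and $\bar z$, and then for every smooth $u$. So $\mu_\psi=0$ for all $\psi\in\Psi$, a contradiction.
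\end{proof}

\end{document}
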